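\documentclass[12pt]{amsart}
\usepackage[margin=1in,includeheadfoot]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Harmonic map heat flow with a Dirichlet boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic map heat flow from a compact surface with boundary into an arbitrary closed manifold, with smooth Dirichlet data which may depend on time. We show that no singularity forms on the boundary in finite time.
\end{abstract}
\maketitle

\section{Introduction}

Solutions of a geometric evolution equation in its critical dimension may lose regularity by concentrating energy at isolated points. When the domain has a boundary, a basic question is whether these points can lie on it. The answer depends on the boundary condition, and the usual bubbling analysis does not provide it.

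The harmonic map heat flow
\[
\partial_tu=\Delta_gu+A(u)(du,du)
\]
is the gradient flow of the Dirichlet energy for maps from $(M,g)$ into a closed submanifold $N$ of a Euclidean space, whose second fundamental form is denoted by $A$. For nonpositively curved targets, global smooth solutions were found by Eells-Sampson \cite{ES}, and by Hamilton \cite{Ham} when $M$ has a boundary. If $M$ is a closed surface and $N$ is arbitrary, Struwe \cite{Struwe} constructed a global weak solution with finitely many singular points, at which harmonic spheres bubble off. The bubbling was analyzed further by Qing \cite{Qing}, Ding-Tian \cite{DT} and Lin-Wang \cite{LW}.

Chang \cite{Chang} extended Struwe's theory to the Dirichlet problem in 1989. His theory allows the singular points to lie on $\partial M$. By a theorem of Lemaire \cite{Lem}, no harmonic disk can bubble off at such a point. This does not exclude harmonic spheres which approach the boundary while shrinking much faster than their distance from it. The energy identity in that situation was proved by Huang-Wang \cite{HW}; see also Jost-Liu-Zhu \cite{JLZ}. For strictly convex domains, Poon \cite{Poon} obtained a monotonicity formula and studied singularities of type I.

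Finite time singularities do occur in the Dirichlet problem. The first example is due to Chang-Ding-Ye \cite{CDY}, and D\'avila-del Pino-Wei \cite{DPW} produced blow-up at any prescribed finite set of interior points of a planar domain. Time-dependent boundary data were recently studied in the equivariant class by Samuelian \cite{Sam} and Xiang \cite{Xiang}. Under a \emph{free} boundary condition, Sire-Wei-Zheng \cite{SWZ} constructed solutions which blow up on the boundary, in answer to a question of Chen-Lin \cite{CL}. As far as we know, it has remained undecided whether this can happen under a Dirichlet condition, even for maps from the disk to $S^2$. Here we prove that it cannot.

Let $(M,g)$ be a compact connected Riemannian surface with smooth nonempty boundary, let $0<T<\infty$, and let $\varphi\in C^\infty(\partial M\times[0,T],N)$. We consider a solution $u\in C^\infty(M\times[0,T),N)$ of
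\begin{equation}\label{eq:flow}
\begin{cases}
\partial_tu=\Delta_gu+A(u)(du,du)&\text{in } M\times[0,T),\\
u=\varphi&\text{on }\partial M\times[0,T).
\end{cases}
\end{equation}
Its blow-up set is
\[
\Sigma:=\{p\in M\ |\ |du|(p_n,t_n)\to\infty\text{ for some }p_n\to p\text{ and }t_n\to T\}.
\]

\begin{thm}\label{thm:main}
For every smooth solution of \eqref{eq:flow},
\[
\Sigma\cap\partial M=\emptyset .
\]
Consequently $u$ extends smoothly to $W\times[0,T]$ for some neighborhood $W$ of $\partial M$.
\end{thm}

The theorem needs no smallness, symmetry, convexity or curvature assumption. Applied just before each singular time, it shows that all singular points of the Struwe-Chang solution with smooth data are interior points.

Our starting point is the work of Liu-Zhu \cite{LZ}, who excluded boundary blow-up for the super-Liouville equation without a maximum principle. They use a Pohozaev identity at the Dirichlet boundary, control its error terms by potential estimates, and compare the result with the definite amount of energy carried by a bubble. The direct analogue of their theorem is false for harmonic maps. Indeed, the maps $z\mapsto e^{-n}(z-1+\frac1n)^{-1}$ from the unit disk to $S^2=\mathbb C\cup\{\infty\}$ are harmonic and their boundary values converge smoothly, yet they bubble at $z=1$. We therefore use the scheme of \cite{LZ} for a different purpose, namely to bound the \emph{speed} at which a bubble can approach the boundary.

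In isothermal coordinates with $g=\rho^2(dx^2+dy^2)$ and $M=\{y\ge0\}$, let $\tau$ be the Euclidean tension field, $\cT$ the stress-energy tensor and $X=\rho^{-2}\nabla(y\rho)$. For a cut-off function $\zeta$ we have the Pohozaev type identity (Lemma \ref{lem:poho})
\begin{equation}\label{eq:poho}
\begin{split}
&\int\zeta^2\langle\tau,X\cdot\nabla u\rangle+\frac12\int_{y=0}\frac{\zeta^2}{\rho}|\nabla u|^2\,dx\\
&\qquad=\int_{y=0}\frac{\zeta^2}{\rho}|\varphi_x|^2\,dx+\int y\zeta^2\,\cT_{ij}\,\partial_i\partial_j(\rho^{-1})-\int\cT_{ij}X^j\partial_i(\zeta^2).
\end{split}
\end{equation}
The first integral measures the flux of energy toward the boundary, and the second one opposes it. The main difficulty is to absorb the last integral into the second. We do this by combining a Carleman type estimate, which holds across any bubble tree (Lemma \ref{lem:carleman}), with a potential estimate outside the bubbles (Lemma \ref{lem:exterior}).

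We then introduce a localized first moment $m_h(t)$ of the energy density. As long as all bubbles are within distance $h$ of the boundary, it satisfies
\[
m_h'(t)\ge-Ch|\log h|\,\omega(t)^2,\qquad \omega(t):=1+\|\partial_tu(t)\|_{L^2(M)} .
\]
It follows that lowering the highest bubble from height $\lambda^k$ to height $\lambda^{k+1}$, for a fixed small $\lambda$, uses up an amount at least $c/k$ of the finite integral $\int_0^T\omega^2dt$. Since the harmonic series diverges, the boundary is never reached.

Following concentrated energy by means of the stress-energy tensor is familiar from Ginzburg-Landau dynamics \cite{JS}. For an exclusion of boundary blow-up in another critical parabolic problem, see Suzuki \cite{Suz}. Our argument uses $T<\infty$, and we make no claim about bubbling as $t\to\infty$.

\medskip
\noindent\textbf{Notations:} We write $z=(x,y)=x+iy$ and
\[
Q_r=[-r,r]\times[0,r],\qquad B_r^+(z_0)=B_r(z_0)\cap\{y\ge0\},
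\]
and omit the center when it is $0$. We fix a smooth $\gamma:\R\to[0,1]$ with $\gamma=1$ on $(-\infty,1]$ and $\gamma=0$ on $[2,\infty)$. The Hardy-Littlewood maximal operator on $\R^2$ is $\cM$. In coordinates, all derivatives and integrals are Euclidean, and an integral without a domain is taken over $\{y>0\}$. Constants $C,c>0$ may depend on the solution and on the chart, but not on the time or on the scales $h,\ell,r,R,s$.

\medskip
Section 2 contains the energy estimates, the small energy regularity, the Pohozaev type identity and the estimates needed for its error terms. In Section 3 we bound the flux of energy toward the boundary and deduce Theorem \ref{thm:main}.

\section{Some basic lemmas}

Throughout the paper $u$ is a fixed smooth solution of \eqref{eq:flow}. Since $\varphi$ depends on time, the energy need not decrease. We control it by the $L^1$ estimate for the normal derivative used in \cite[Lemma 2.6]{LZ}.

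\begin{lem}\label{lem:energy}
There is $E_0\ge1$ such that, for all $t<T$,
\[
\int_M|du(t)|^2\le E_0,\qquad \int_{\partial M}|\partial_\nu u(t)|\le C\omega(t),\qquad\text{and}\qquad \int_0^T\omega^2\,dt<\infty .
\]
\end{lem}

\begin{proof}
Let $E(t)=\frac12\int_M|du(t)|^2$. The harmonic extension of $\varphi(\cdot,t)$ is bounded in $C^1(M)$, and it differs from $u(t)$ by the Green potential of $-\Delta_gu$. The Poisson kernel is nonnegative and has integral $1$ over $\partial M$. Hence
\[
\int_{\partial M}|\partial_\nu u|\le C+\int_M|\Delta_gu|\le C(\omega+E).
\]
Therefore
\[
E'=-\|\partial_tu\|_{L^2}^2+\int_{\partial M}\langle\partial_t\varphi,\partial_\nu u\rangle\le-\frac12\|\partial_tu\|_{L^2}^2+C(1+E),
\]
and Gronwall's inequality gives the three assertions.
\end{proof}

In particular,
\[
\cD(t):=\Big(\int_t^T\omega^2\Big)^{1/2}\longrightarrow0\qquad\text{as }t\to T.
\]

Fix a point of $\partial M$. Choose isothermal coordinates centered there and defined on $Q_3$, in which $g=\rho^2|dz|^2$ and $\partial M=\{y=0\}$. The flow becomes
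\begin{equation}\label{eq:local}
\rho^2\partial_tu=\tau:=\Delta u+A(u)(\nabla u,\nabla u),\qquad u(x,0,t)=\varphi(x,t).
\end{equation}
Here $\tau$ is the part of $\Delta u$ tangent to $N$, and
\[
\|\tau(t)\|_{L^2(Q_3)}\le C\omega(t),\qquad \int_{Q_3}|\nabla u(t)|^2\le E_0 .
\]
If $\zeta$ is $C^1$ with compact support in $(-3,3)\times[0,3)$, integration by parts gives
\begin{equation}\label{eq:locid}
\frac{d}{dt}\,\frac12\int\zeta|\nabla u|^2=-\int\zeta\rho^{-2}|\tau|^2-\int\rho^{-2}\langle\tau,\nabla\zeta\cdot\nabla u\rangle-\int_{y=0}\zeta\langle\varphi_t,u_y\rangle\,dx .
\end{equation}
By Lemma \ref{lem:energy},
\begin{equation}\label{eq:locder}
\Big|\frac{d}{dt}\int\zeta|\nabla u|^2\Big|\le C\big(\|\zeta\|_\infty\,\omega^2+\|\nabla\zeta\|_\infty\,\omega\big).
\end{equation}
The right side is integrable in time. So the measures $|\nabla u(t)|^2dx\,dy$ converge weakly, as $t\to T$, to a finite measure $\mu$ on $(-3,3)\times[0,3)$. Taking $\zeta=\gamma(2|z-z_0|/r)$ with $z_0\in Q_2$ and $r\le\frac12$, we also obtain
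\begin{equation}\label{eq:twosided}
\int_{B^+_{r/2}(z_0)}|\nabla u(t)|^2\le\int_{B^+_r(z_0)}|\nabla u(t')|^2+C\cD(\min\{t,t'\})\qquad\text{if }|t-t'|\le r^2 .
\end{equation}

We need the small energy regularity of \cite{Struwe,Chang} in a form which involves a single time. We include the standard argument.

\begin{lem}\label{lem:eps}
For every $\epsilon\in(0,1]$ there is $\delta\in(0,\frac12]$ with the following property. If $z_0\in Q_2$, $0<r\le\delta$, $T-\delta\le t<T$ and
\[
\int_{B_r^+(z_0)}|\nabla u(t)|^2\le\delta,
\]
then $r|\nabla u(z_0,t)|<\epsilon$.
\end{lem}

\begin{proof}
Otherwise there are $z_n\in Q_2$, $r_n\to0$ and $t_n\to T$ such that $r_n|\nabla u(z_n,t_n)|\ge\epsilon$, while the energy of $u(t_n)$ in $B_{r_n}^+(z_n)$ tends to zero. By \eqref{eq:twosided},
\begin{equation}\label{eq:smallcyl}
\sup_{t_n-r_n^2\le t\le t_n}\int_{B^+_{r_n/2}(z_n)}|\nabla u(t)|^2\to0 .
\end{equation}
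Write $P_\sigma(z,t)=\overline{B_\sigma^+(z)}\times[t-\sigma^2,t]$, with $P_0(z,t)=\{(z,t)\}$. Let $\sigma_n\in[0,r_n/2)$ maximize
\[
\Big(\frac{r_n}2-\sigma\Big)\max_{P_\sigma(z_n,t_n)}|\nabla u|,
\]
and let the maximum $L_n$ of $|\nabla u|$ on $P_{\sigma_n}(z_n,t_n)$ be attained at $(z_n',t_n')$. Then
\[
s_n:=\frac{\epsilon}{4L_n}\le\frac12\Big(\frac{r_n}2-\sigma_n\Big),\qquad |\nabla u|\le2L_n\ \text{ on }P_{s_n}(z_n',t_n')\subset P_{\sigma_n+s_n}(z_n,t_n).
\]
The maps $v_n(z,t)=u(z_n'+s_nz,t_n'+s_n^2t)$ satisfy $|\nabla v_n|\le\epsilon/2$ on the rescaled cylinder, and $|\nabla v_n(0,0)|=\epsilon/4$. They solve uniformly parabolic linear equations with bounded right sides, whose coefficients and Dirichlet data are bounded in every $C^k$. By the interior and boundary $W^{2,1}_p$ estimates \cite[Chapter IV]{LSU}, the $\nabla v_n$ are uniformly H\"older continuous on the cylinder of half the size. Hence the energy of $u(t_n')$ in $B^+_{s_n}(z_n')$ is bounded away from zero, contrary to \eqref{eq:smallcyl}.
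\end{proof}

We now fix some constants. Let $\kappa\ge1$ satisfy $|A(V,V)|\le\kappa|V|^2$ and $\|R^N(V,V')\|\le\kappa|V||V'|$ for all tangent vectors $V,V'$, where $R^N$ is the curvature tensor of $N$. There is $C_0\ge1$ such that every compactly supported $C^{1,1}$ map $v$ on $\R^2$ satisfies
\begin{equation}\label{eq:interp}
|\nabla v|^2\le C_0\|v\|_\infty\,\cM(|\Delta v|).
\end{equation}
This is a pointwise interpolation inequality of the kind studied in \cite{MS}. To see it, subtract from $v$ the potential $\frac1{2\pi}\int_{B_r(z)}\log(|\cdot-z'|/r)\Delta v(z')dz'$. The gradient of this potential at $z$ is at most $Cr\cM(|\Delta v|)(z)$, and its $L^1(B_r(z))$ norm is at most $Cr^4\cM(|\Delta v|)(z)$. The difference is harmonic in $B_r(z)$, so
\[
|\nabla v(z)|\le Cr^{-1}\|v\|_\infty+Cr\cM(|\Delta v|)(z),
\]
and it remains to optimize in $r$.

Let $C_1\ge1$ bound the norm of $\cM$ on $L^2(\R^2)$ and on $L^{6/5}(\R^2)$, and put
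\begin{equation}\label{eq:constants}
\epsilon_0:=\frac1{4\kappa C_0C_1},\qquad \eta:=\frac{\epsilon_0^3}{16E_0}.
\end{equation}
These numbers do not depend on the chart. Define
\[
w(x,y,t):=u(x,y,t)-\varphi(x,t)
\]
and
\[
d(t):=\max\Big(\{0\}\cup\big\{y\ \big|\ (x,y)\in Q_2,\ y|\nabla u(x,y,t)|\ge\eta\big\}\Big).
\]
One may think of $d(t)$ as the height of the highest bubble. By compactness of $Q_2$, the function $d$ is upper semicontinuous on $[0,T)$. Note also that $w=0$ on $\{y=0\}$ and
\begin{equation}\label{eq:w}
|\Delta w|\le2\kappa|\nabla w|^2+|\tau|+C .
\end{equation}

\begin{lem}\label{lem:chart}
After a dilation of the chart, there is $T_0<T$ such that the following hold.
\begin{itemize}
\item[(1)] For $t\in[T_0,T)$, we have $|\nabla u|\le\eta$ in $Q_2\setminus B_{1/8}$ and $|\varphi_x|\le\eta$ on $[-2,2]$.
\item[(2)] $d(t)\to0$ as $t\to T$.
\item[(3)] For $t\in[T_0,T)$, we have $|w|\le\epsilon_0$ in $Q_2\cap\{y>d(t)\}$.
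\end{itemize}
\end{lem}

\begin{proof}
\textbf{Step 1.} Proof of (1) and (2).

Let $\delta'$ be given by Lemma \ref{lem:eps} for $\epsilon=\eta/16$. Choose $r_0\le\delta'$ with $\mu(B^+_{2r_0}\setminus\{0\})<\delta'$. For $0<\sigma<r_0$, the energy of $u(t)$ in the compact half annulus $\{\sigma/2\le|z|\le3r_0/2,\ y\ge0\}$ is less than $\delta'$ when $t$ is close to $T$. For such $t$, Lemma \ref{lem:eps} on $B^+_{|z|/2}(z)$ gives
\begin{equation}\label{eq:decay}
|z||\nabla u(z,t)|<\frac\eta8\qquad\text{for }\sigma\le|z|\le r_0 .
\end{equation}
The left side is invariant under dilations. We dilate the chart so that the new $Q_3$ lies in the old $B^+_{r_0}$ and $|\varphi_x|\le\eta$. Then, for each $\sigma>0$, the inequality in \eqref{eq:decay} holds on $Q_2\setminus B_\sigma$ for all $t$ close to $T$. The choice $\sigma=\frac18$ gives (1). Since $y\le|z|$, we also get $d(t)\le\sigma$ for $t$ close to $T$, which is (2).

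\step{Step 2.} Proof of (3).

Let $d(t)<y\le2$. On this horizontal segment, $|w_x|\le\eta/y+\eta\le3\eta/y$. At its ends, $|w(\pm2,y)|\le2\eta<\epsilon_0/2$ by (1). If $|w|>\epsilon_0$ at some point of the segment, then $|w|\ge\epsilon_0/2$ on a subsegment of length $\epsilon_0y/(3\eta)$. Using the Cauchy-Schwarz inequality on vertical segments, we find
\[
\frac{\epsilon_0^3\,y}{12\eta}\le\int_{-2}^2|w(x,y)|^2dx\le y\int_{Q_2}|u_y|^2\le yE_0 .
\]
This contradicts \eqref{eq:constants}.
\end{proof}

From now on the chart is the one given by Lemma \ref{lem:chart}. The remaining lemmas of this section concern a single time $t\in[T_0,T)$, which we suppress. Set
\[
H:=y\rho,\qquad X:=\rho^{-2}\nabla H,\qquad \cT_{ij}:=\langle\partial_iu,\partial_ju\rangle-\frac12|\nabla u|^2\delta_{ij}.
\]
The function $H$ is chosen so that the symmetric part of $\nabla X$ vanishes on the boundary. This is why no convexity assumption is needed.

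\begin{lem}\label{lem:poho}
The identity \eqref{eq:poho} holds for every smooth $\zeta$ with compact support in $(-1,1)\times[0,1)$.
\end{lem}

\begin{proof}
We have $\partial_i\cT_{ij}=\langle\Delta u,\partial_ju\rangle=\langle\tau,\partial_ju\rangle$. Multiplication by $\zeta^2X^j$ and integration give
\[
\int\zeta^2\langle\tau,X\cdot\nabla u\rangle=-\int_{y=0}\zeta^2\cT_{2j}X^j\,dx-\int\zeta^2\cT_{ij}\partial_iX^j-\int\cT_{ij}X^j\partial_i(\zeta^2).
\]
Since $X^j=\rho^{-1}\delta_{j2}-y\,\partial_j(\rho^{-1})$, on $\{y=0\}$ we have
\[
\cT_{2j}X^j=\rho^{-1}\Big(\frac12|\nabla u|^2-|\varphi_x|^2\Big).
\]
Moreover,
\[
\partial_iX^j=\big(\partial_i(\rho^{-1})\delta_{j2}-\partial_j(\rho^{-1})\delta_{i2}\big)-y\,\partial_i\partial_j(\rho^{-1}).
\]
The bracket is antisymmetric in $i,j$, so its contraction with $\cT$ is zero.
\end{proof}

The next lemma says that there is little energy in the neck region far above the bubbles.

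\begin{lem}\label{lem:neck}
Let $0<\ell\le h\le\theta\le\frac12$ and suppose that $d(t)\le\theta\ell$. Then, with $C$ independent of $\theta$,
\[
\int_{Q_1\cap\{\ell\le y\le h\}}|\nabla u|^2\le\frac{C}{|\log\theta|}+\frac{Ch\omega}{\theta}.
\]
\end{lem}

\begin{proof}
Let $\zeta_0(y)$ be the continuous function which equals $1$ on $[\ell,h]$, vanishes outside $[\theta\ell,h/\theta]$, and is affine in $\log y$ on the two remaining intervals. For $\zeta=\gamma(|x|)\zeta_0(y)$ we have
\[
y|\nabla\zeta|\le\frac1{|\log\theta|}+\frac{Ch}\theta .
\]
By Lemma \ref{lem:chart}, $|w|\le\epsilon_0$ wherever $\zeta\ne0$. By Hardy's inequality, $\|w/y\|_{L^2(Q_2)}\le2E_0^{1/2}$. We pair $\Delta w$ with $\zeta^2w$ and use \eqref{eq:w} and $2\kappa\epsilon_0\le\frac12$. This gives
\[
\frac12\int\zeta^2|\nabla w|^2\le2\int y|\nabla\zeta|\frac{|w|}{y}|\nabla w|+\frac h\theta\int_{Q_2}\frac{|w|}y\,(|\tau|+C)\le\frac{C}{|\log\theta|}+\frac{Ch\omega}\theta .
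\]
The contribution of $\varphi_x$ to the energy of $u$ in the strip is at most $Ch$.
\end{proof}

We end this section with two estimates based on potentials. Let
\[
G(z,z')=\frac1{2\pi}\log\frac{|\bar z-z'|}{|z-z'|},\qquad \Psi(z):=\kappa\int_{Q_2}G(z,z')|\nabla u(z')|^2dz' .
\]
On $Q_1$ the function $\Psi$ is smooth and nonnegative. It vanishes on $\{y=0\}$ and satisfies $-\Delta\Psi=\kappa|\nabla u|^2$. Since $G(z,z')\le\frac1{2\pi}\log(1+2y/|z-z'|)$, we have $G(z,\cdot)\le C$ outside $B_{y/2}(z)$ and $\int_{B_{y/2}(z)}G(z,\cdot)\le Cy^2$. Thus, for $z=(x,y)\in Q_1$ with $y>0$,
\begin{equation}\label{eq:Psi}
\sup_{B_{y/2}(z)}|\nabla u|\le\frac2y\quad\Longrightarrow\quad\Psi(z)\le C .
\end{equation}

The first estimate controls the energy on the set where $\Psi$ is bounded by the boundary term in \eqref{eq:poho}. It requires no smallness. As in H\"ormander's $L^2$ method \cite{Hor}, the weight $e^{-\Psi}$ compensates for the curvature of a bundle.

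\begin{lem}\label{lem:carleman}
For every $r>0$ and every smooth real $\zeta$ with compact support in $(-1,1)\times[0,1)$,
\[
\int e^{-y/r}e^{-\Psi}\zeta^2|\nabla u|^2\le2r\int_{y=0}\zeta^2|\nabla u|^2dx+12r^2\int\big(\zeta^2|\tau|^2+|\nabla\zeta|^2|\nabla u|^2\big).
\]
\end{lem}

\begin{proof}
Let $D$ be the pull-back of the Levi-Civita connection to $u^*TN\otimes\mathbb C$. We use the Hermitian product $(f_1,f_2)=e^{-\Psi}\langle f_1,\overline{f_2}\rangle$ and the operators
\[
D'=\tfrac12(D_x-iD_y)-\Psi_z,\qquad D''=\tfrac12(D_x+iD_y).
\]
They satisfy
\[
\partial_z(f_1,f_2)=(D'f_1,f_2)+(f_1,D''f_2),\qquad\partial_{\bar z}(f_1,f_2)=(D''f_1,f_2)+(f_1,D'f_2).
\]
Their commutator is the Hermitian endomorphism
\[
\Theta:=D''D'-D'D''=-\frac i2R^N(u_x,u_y)+\frac\kappa4|\nabla u|^2 .
\]
It is nonnegative, because $\|R^N(u_x,u_y)\|\le\frac\kappa2|\nabla u|^2$.

Put $f=\zeta(u_x-iu_y)$, $q=(f,f)=e^{-\Psi}\zeta^2|\nabla u|^2$ and $\sigma=D''f$. Since $D_xu_y=D_yu_x$ and $D_xu_x+D_yu_y=\tau$, we have
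\begin{equation}\label{eq:sigma}
\sigma=\frac12\zeta\tau+\zeta_{\bar z}(u_x-iu_y),\qquad(\sigma,\sigma)\le\frac12\big(\zeta^2|\tau|^2+|\nabla\zeta|^2|\nabla u|^2\big).
\end{equation}
We apply $\partial_z$ to $\partial_{\bar z}q=(\sigma,f)+(f,D'f)$, and use $D''D'f=D'\sigma+\Theta f$ and $(f,D'\sigma)=\partial_{\bar z}(f,\sigma)-(\sigma,\sigma)$. The result is
\begin{align*}
\frac14\Delta q&=2\operatorname{Re}\partial_z(\sigma,f)+(D'f,D'f)+(f,\Theta f)-(\sigma,\sigma)\\
&\ge2\operatorname{Re}\partial_z(\sigma,f)-(\sigma,\sigma).
\end{align*}
Multiply by $4\xi$, where $\xi=r(1-e^{-y/r})$, and integrate by parts. Since $0\le\xi\le r$, $\xi(0)=0$ and $\xi'(0)=1$, we get
\begin{align*}
\frac1r\int e^{-y/r}q&\le\int_{y=0}q\,dx+4\int e^{-y/r}q^{1/2}(\sigma,\sigma)^{1/2}+4r\int(\sigma,\sigma)\\
&\le\int_{y=0}q\,dx+\frac1{2r}\int e^{-y/r}q+12r\int(\sigma,\sigma).
\end{align*}
Together with \eqref{eq:sigma}, this is the required inequality.
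\end{proof}

The second estimate limits the growth of the energy as one moves away from the bubbles. Given $\Lambda\ge1$, we call a pair $(Z,R)$ \emph{$\Lambda$-admissible} if $R>0$ and $Z\subset[-\frac14,\frac14]\times\{0\}$ is a nonempty set of at most $\Lambda$ points with mutual distances at least $4R$. For such a pair we write
\[
U_r:=\bigcup_{p\in Z}B_r^+(p),\qquad a(r):=\int_{U_{2r}\setminus U_r}|\nabla u|^2 .
\]

\begin{lem}\label{lem:exterior}
Let $(Z,R)$ be $\Lambda$-admissible. Suppose that $|w|\le\epsilon_0$ and $R|\nabla u|\le\Lambda$ in $Q_1\setminus U_R$. Then, for $2R\le s\le\frac18$,
\[
a(s)\le C\Big(\frac sR\Big)^{2/3}a(R)+Cs^2|\log s|\,\omega^2,
\]
where $C$ depends on $\Lambda$ but not on $Z$.
\end{lem}

\begin{proof}
\textbf{Step 1.} Removal of the quadratic term.

Let $\beta=\gamma(2|z|)-\sum_{p\in Z}\gamma(|z-p|/R)$. This function takes values in $[0,1]$, vanishes on $U_R$ and outside $B_1$, and equals $1$ on $B^+_{1/2}\setminus U_{2R}$. Let $v$ be the odd extension of $\beta w$ across $\{y=0\}$. It is $C^{1,1}$, it is supported in $\overline{B_1}$, and $|v|\le\epsilon_0$. Put $F=|\Delta v|$.

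We use \eqref{eq:w}, together with the gradient bounds on $U_{2R}\setminus U_R$ and on $B_1^+\setminus B_{1/2}$. They give
\[
F\le2\kappa|\nabla v|^2+f_1+f_2,
\]
where $f_1$ and $f_2$ are the even extensions of
\[
(|\tau|+C)\mathbf 1_{B_1^+}\qquad\text{and}\qquad C\big(R^{-1}(1+|\nabla u|)+R^{-2}|w|\big)\mathbf 1_{U_{2R}\setminus U_R}.
\]
The set $U_{2R}\setminus U_R$ is a disjoint union of half annuli, and $w$ vanishes at the ends of each half circle in it. By the Poincar\'e inequality on these half circles and H\"older's inequality,
\begin{equation}\label{eq:f12}
\|f_1\|_{L^2}\le C\omega,\qquad\|f_2\|_{L^{6/5}}\le CR^{2/3}\|f_2\|_{L^2}\le CR^{-1/3}\big(a(R)^{1/2}+R\big).
\end{equation}
By \eqref{eq:interp} and \eqref{eq:constants},
\[
F\le(2C_1)^{-1}\cM F+f_1+f_2 .
\]
We iterate this inequality, as in the construction of Rubio de Francia \cite{RdF}. The operator $\cM$ is monotone and sublinear, and $(2C_1)^{-k}\cM^kF\to0$ uniformly because $F$ is bounded. Hence, almost everywhere,
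\[
F\le F_1\mathbf 1_{B_1}+F_2,\qquad F_j:=\sum_{k\ge0}(2C_1)^{-k}\cM^kf_j,
\]
and $\|F_1\|_{L^2}\le2\|f_1\|_{L^2}$, $\|F_2\|_{L^{6/5}}\le2\|f_2\|_{L^{6/5}}$.

\step{Step 2.} Potential estimates.

Since $v$ has compact support,
\[
|\nabla v|\le V_1+V_2,\qquad V_1:=|z|^{-1}*(F_1\mathbf 1_{B_1}),\quad V_2:=|z|^{-1}*F_2 .
\]
The kernel $|z|^{-1}$ has $L^1$ norm $2\pi s$ on $B_s$, and $L^2$ norm at most $C|\log s|^{1/2}$ on $B_2\setminus B_s$. Since $U_{2s}\subset B_{1/2}$ has area at most $Cs^2$, Young's inequality gives
\[
\|V_1\|_{L^2(U_{2s})}\le Cs|\log s|^{1/2}\omega .
\]
By the Hardy-Littlewood-Sobolev inequality, $\|V_2\|_{L^3}\le C\|F_2\|_{L^{6/5}}$. So \eqref{eq:f12} gives
\[
\|V_2\|_{L^2(U_{2s})}\le Cs^{1/3}\|V_2\|_{L^3}\le C(s/R)^{1/3}a(R)^{1/2}+Cs .
\]
On $U_{2s}\setminus U_s$ we have $|\nabla u|\le|\nabla v|+1$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

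We first combine Lemmas \ref{lem:poho}, \ref{lem:carleman} and \ref{lem:exterior} into a one-sided bound for the flux of energy toward the boundary. The set $\cC$ below will contain all the bubbles. Nothing is assumed about $u$ on $\cC$.

\begin{prop}[Flux estimate]\label{prop:flux}
For every $\Lambda\ge1$ there are $R_0,C>0$ with the following property. Let $t\in[T_0,T)$, let $(Z,R)$ be $\Lambda$-admissible with $R\le R_0$, and let $\cC\subset U_R$ be a measurable set such that
\begin{equation}\label{eq:hyp}
|w|\le\epsilon_0,\qquad R|\nabla u|\le\Lambda,\qquad\Psi\le\Lambda\qquad\text{in }Q_1\setminus\cC .
\end{equation}
Then
\begin{equation}\label{eq:flux}
\int_{\cC}\langle\tau,X\cdot\nabla u\rangle+\Lambda\omega\|\nabla u\|_{L^2(U_R\setminus\cC)}\le CR|\log R|\,\omega^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $K\ge2$ be a large number, and put $s=KR$ and $R_0=1/(8K)$. Until $K$ is fixed, constants may depend on $\Lambda$ but not on $K$. Define
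\[
\zeta:=1-\prod_{p\in Z}\big(1-\gamma(|z-p|/s)\big),\qquad b:=\int_{y=0}\zeta^2|\nabla u|^2dx .
\]
In the upper half plane, $\zeta=1$ on $U_s$, $\zeta=0$ outside $U_{2s}$, and $|\nabla\zeta|\le C/s$.

\step{Step 1.} The energy on the support of $\nabla\zeta$.

On $U_{2R}\setminus U_R$ we have $\zeta=1$, $y\le2R$ and $\Psi\le\Lambda$. So Lemma \ref{lem:carleman} with $r=R$ gives
\[
a(R)\le C\big(Rb+R^2\omega^2+K^{-2}a(s)\big).
\]
Inserting this into Lemma \ref{lem:exterior}, we obtain
\[
a(s)\le CK^{-1/3}sb+CK^{-4/3}a(s)+Cs^2|\log s|\,\omega^2 .
\]
For $K$ large, this yields
\begin{equation}\label{eq:as}
a(s)\le CK^{-1/3}sb+Cs^2|\log s|\,\omega^2 .
\end{equation}

\step{Step 2.} The Pohozaev type identity.

The support of $\zeta$ meets $\{y=0\}$ in a set of length at most $Cs$, and $y\le2s$ on it. Thus the first two integrals on the right of \eqref{eq:poho} are at most $Cs$. The third is at most $Cs^{-1}a(s)$ in absolute value. With $c_1=\frac14\min_{Q_1}\rho^{-1}$, we get from \eqref{eq:as}
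\[
\int\zeta^2\langle\tau,X\cdot\nabla u\rangle+2c_1b\le CK^{-1/3}b+Cs|\log s|\,\omega^2 .
\]
We fix $K$ so large that \eqref{eq:as} holds and $CK^{-1/3}\le c_1$ in the last inequality. Then
\begin{equation}\label{eq:good}
\int\zeta^2\langle\tau,X\cdot\nabla u\rangle+c_1b\le Cs|\log s|\,\omega^2 .
\end{equation}

\step{Step 3.} The region outside $\cC$.

Lemma \ref{lem:carleman} with $r=s$, together with \eqref{eq:hyp} and \eqref{eq:as}, shows that
\[
\|\zeta\nabla u\|_{L^2(Q_1\setminus\cC)}^2\le C\big(sb+s^2|\log s|\,\omega^2\big).
\]
Since $\zeta=1$ on $U_R$, the left side of \eqref{eq:flux} is at most
\[
\int\zeta^2\langle\tau,X\cdot\nabla u\rangle+C\omega\|\zeta\nabla u\|_{L^2(Q_1\setminus\cC)}
\le\int\zeta^2\langle\tau,X\cdot\nabla u\rangle+c_1b+Cs|\log s|\,\omega^2 .
\]
Now \eqref{eq:flux} follows from \eqref{eq:good}.
\end{proof}

Next we define the moment $m_h$. Bubbles may travel along the boundary over distances much larger than their height, so we let the solution itself determine the cut-off.

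Let $\delta$ be given by Lemma \ref{lem:eps} for $\epsilon=\eta/2$ in the present chart, and increase $T_0$ so that $T_0\ge T-\delta$. Let $0<h\le h_0$, where $h_0\le\min\{\delta,\frac1{80}\}$ will be decreased finitely many times. For $(x,y)\in Q_1$ and $t\in[T_0,T)$, set
\begin{align*}
S_h(x,t)&:=\int\gamma\Big(\frac{|z'-(x,0)|}{5h}\Big)|\nabla u(z',t)|^2dz',\\
\chi_h(x,y,t)&:=\Big(1-\gamma\Big(\frac{2S_h(x,t)}\delta\Big)\Big)\,\gamma\Big(\frac y{2h}\Big),\\
m_h(t)&:=\frac12\int_{Q_1}\chi_hH|\nabla u(t)|^2 .
\end{align*}
These functions are smooth. At each time define
\[
I:=\{x\ |\ S_h\ge\delta/2\},\qquad\cC:=\{(x,y)\in Q_1\ |\ S_h>\delta,\ y<2h\},\qquad\cG:=(I\times[0,4h])\setminus\cC .
\]
By Lemma \ref{lem:chart}(1), $S_h\le Ch^2$ for $|x|\ge\frac14$. So $I\subset[-\frac14,\frac14]$ when $h_0$ is small. The function $\chi_h$ equals $1$ on $\cC$ and vanishes outside $\cC\cup\cG$. Its space and time derivatives vanish outside $\cG$.

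\begin{lem}\label{lem:der}
If $h_0$ is small, then for $0<h\le h_0$ and $t\in[T_0,T)$ the following hold.
\begin{itemize}
\item[(1)] $|m_h'(t)|\le C(h\omega^2+\omega)$.
\item[(2)] If $d(t)\le h$, then $m_h'(t)\ge-Ch|\log h|\,\omega^2$.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{Step 1.} The derivative of $m_h$.

We use \eqref{eq:locid} with the test function $\chi_hH$, which vanishes on $\{y=0\}$, and add the term coming from its dependence on time:
\begin{align*}
m_h'={}&-\int\chi_hH\rho^{-2}|\tau|^2-\int\chi_h\langle\tau,X\cdot\nabla u\rangle\\
&-\int H\rho^{-2}\langle\tau,\nabla\chi_h\cdot\nabla u\rangle+\frac12\int H\,\partial_t\chi_h\,|\nabla u|^2 .
\end{align*}
The energy bound gives $|\nabla\chi_h|\le C/h$, and \eqref{eq:locder} gives $|\partial_t\chi_h|\le C(\omega^2+\omega/h)$. Also $H\le Ch$ on $\cC\cup\cG$. Therefore
\begin{equation}\label{eq:mprime}
\Big|m_h'+\int_{\cC}\langle\tau,X\cdot\nabla u\rangle\Big|\le Ch\omega^2+C_2\,\omega\|\nabla u\|_{L^2(\cG)}
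\end{equation}
with $C_2$ independent of $h$ and $t$. This proves (1). It also proves (2) when $I$ is empty. Assume from now on that $I\ne\emptyset$ and $d(t)\le h$.

\step{Step 2.} Covering of the bubbles.

Let $Z$ be a maximal subset of $I\times\{0\}$ whose points have mutual distances at least $h$. Each half ball $B^+_{10h}(p)$ with $p\in Z$ carries energy at least $\delta/2$, and no point lies in more than $21$ of them. So $Z$ has at most $J:=\lceil42E_0/\delta\rceil$ points. With $R=5h$ we have $I\times[0,4h]\subset U_R$.

If two points of $Z$ are at distance less than $4R$, we discard one of them and replace $R$ by $5R$. This preserves the inclusion. After fewer than $J$ such steps we reach a $J$-admissible pair $(Z,R)$ with
\[
h\le R\le5^Jh,\qquad\cC\cup\cG\subset U_R .
\]

\step{Step 3.} Verification of \eqref{eq:hyp}.

We claim that every $z=(x,y)\in Q_1\setminus\cC$ satisfies
\begin{equation}\label{eq:outside}
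|w(z)|\le\epsilon_0,\qquad h|\nabla u(z)|\le1,\qquad y|\nabla u|\le2\ \text{ on }B_{y/2}(z).
\end{equation}
If $y\ge2h$, then $B_{y/2}(z)$ lies in $Q_2$, strictly above the height $y/2\ge d(t)$. So \eqref{eq:outside} follows from the definition of $d$ and Lemma \ref{lem:chart}(3).

If $y<2h$, then $S_h(x,t)\le\delta$. So the energy in $B^+_{5h}((x,0))$ is at most $\delta$, and Lemma \ref{lem:eps} gives $h|\nabla u|\le\eta$ on $B^+_{4h}((x,0))$. This half ball contains $B_{y/2}(z)$ and the segment from $(x,0)$ to $z$. In particular $|w(z)|\le2\eta\le\epsilon_0$, and \eqref{eq:outside} holds again.

By \eqref{eq:outside} and \eqref{eq:Psi}, the conditions \eqref{eq:hyp} hold for some $\Lambda\ge\max\{5^J,C_2\}$ which is independent of $h$ and $t$. We take $h_0\le5^{-J}R_0$, where $R_0$ corresponds to this $\Lambda$. Then (2) follows from \eqref{eq:mprime} and Proposition \ref{prop:flux}.
\end{proof}

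The moment must drop by a definite amount when the highest bubble descends.

\begin{lem}\label{lem:drop}
There are $c_0>0$ and $\lambda\in(0,1)$ such that, after decreasing $h_0$ and increasing $T_0$, the following hold for $0<h\le h_0$ and $t\in[T_0,T)$.
\begin{itemize}
\item[(1)] If $d(t)=h$, then $m_h(t)\ge2c_0h$.
\item[(2)] If $d\le\lambda h$ on $(t,T)$, then $m_h(t)\le c_0h$.
\end{itemize}
\end{lem}

\begin{proof}
If $d(t)=h$, there is a point $z_0=(x_0,h)$ with $h|\nabla u(z_0,t)|\ge\eta$. It lies in $B_{1/8}$ by Lemma \ref{lem:chart}(1). By Lemma \ref{lem:eps}, the energy in $B_{h/2}(z_0)$ exceeds $\delta$. Hence $B_{h/2}(z_0)\subset\cC$, and
\[
m_h(t)\ge\frac14\,\delta h\min_{Q_1}\rho=:2c_0h .
\]

For (2), let $\lambda=\theta^2$, where $\theta\in(0,\frac12]$ is to be chosen, and require $4h_0\le\theta$. If $t\le t'\le t+h^2$ and $t'<T$, then Lemma \ref{lem:der}(1) gives
\begin{equation}\label{eq:shift}
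m_h(t)\le m_h(t')+Ch\cD(T_0)\le C\int_{Q_1\cap\{y\le4h\}}y|\nabla u(t')|^2+Ch\cD(T_0).
\end{equation}

\step{Case 1:} $t+h^2<T$.

Choose $t'\in(t,t+h^2)$ with $h\omega(t')\le\cD(T_0)$. We split the integral in \eqref{eq:shift} at $y=\theta h$. On the lower part we use the energy bound. On the upper part we apply Lemma \ref{lem:neck} with $\ell=\theta h$ and with $4h$ in place of $h$, which is allowed because $d(t')\le\theta^2h$. This gives
\[
m_h(t)\le Ch\Big(\theta+\frac1{|\log\theta|}+\frac{\cD(T_0)}\theta\Big).
\]

\step{Case 2:} $t+h^2\ge T$.

We let $t'\to T$ in \eqref{eq:shift}. The set $Q_1\cap\{y\le4h\}$ is compact and the weight $y$ vanishes on the boundary. So the weak convergence to $\mu$ gives
\[
m_h(t)\le Ch\Big(\mu\big(Q_1\cap\{0<y\le4h_0\}\big)+\cD(T_0)\Big).
\]
The first term in the bracket tends to zero with $h_0$.

\medskip
The constants in both cases are independent of $\theta$, $h_0$ and $T_0$. We obtain (2) by choosing first $\theta$ small, and then $h_0$ small and $T_0$ close to $T$.
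\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The center $0$ of the chart was an arbitrary point of $\partial M$. We show that $0\notin\Sigma$.

\step{Step 1.} We have $d(t)=0$ for all $t$ close to $T$.

Suppose not. Recall that $d$ is upper semicontinuous and tends to $0$ as $t\to T$. So, for all large integers $k$, we can define
\[
t_k:=\max\{t\in[T_0,T)\ |\ d(t)\ge\lambda^k\},\qquad h_k:=d(t_k)\ge\lambda^k .
\]
The sequence $t_k$ is nondecreasing. It tends to $T$, because $d$ is positive at times arbitrarily close to $T$. Hence $h_k\le h_0$ for large $k$. By construction,
\[
d\le h_k\ \text{ on }[t_k,T),\qquad d<\lambda^{k+1}\le\lambda h_k\ \text{ on }(t_{k+1},T).
\]
Lemma \ref{lem:drop} and Lemma \ref{lem:der}(2) now give
\[
c_0h_k\le m_{h_k}(t_k)-m_{h_k}(t_{k+1})\le Ch_k|\log h_k|\int_{t_k}^{t_{k+1}}\omega^2dt .
\]
Since $|\log h_k|\le k|\log\lambda|$, it follows that
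\[
\int_{t_k}^{t_{k+1}}\omega^2dt\ge\frac ck\qquad\text{for all large }k .
\]
Summing over $k$, we get $\int_0^T\omega^2dt=\infty$, which contradicts Lemma \ref{lem:energy}.

\step{Step 2.} Regularity at $0$.

Let $0<h\le\theta\le\frac12$, with $h$ so small that $T-h^2\ge T_0$ and $d=0$ on $[T-h^2,T)$. Choose $t'\in(T-h^2,T)$ with $h\omega(t')\le\cD(T-h^2)$. We apply Lemma \ref{lem:neck} at time $t'$, let $\ell\to0$, and then use \eqref{eq:twosided}. This gives
\[
\sup_{T-h^2\le t<T}\int_{B^+_{h/2}}|\nabla u(t)|^2\le\frac C{|\log\theta|}+\frac{C\,\cD(T-h^2)}\theta .
\]
We choose first $\theta$ and then $h\le\delta$ so that the right side is at most $\delta$. Lemma \ref{lem:eps} with $r=h/4$ shows that $|\nabla u|\le4/h$ on $B^+_{h/4}\times[T-h^2,T)$. Thus $0\notin\Sigma$, and $\Sigma\cap\partial M=\emptyset$.

Since $\partial M$ is compact, $|du|$ is bounded in a neighborhood of $\partial M$, uniformly for $t<T$. The $W^{2,1}_p$ and Schauder estimates \cite[Chapter IV]{LSU} then bound all derivatives of $u$ up to time $T$ in a smaller neighborhood $W$. Hence $u$ extends smoothly to $W\times[0,T]$.
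\end{proof}

\end{document}
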